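\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}

\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\SL}{\operatorname{SL}}
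\newcommand{\rL}{\operatorname{L}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\module}{\operatorname{mod}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Sfactor}{\mathscr{S}_{\text{\rm factor}}}
\newcommand{\Seqrel}{\mathscr{S}_{\text{\rm eqrel}}}
\newcommand{\Scentr}{\mathscr{S}_{\text{\rm centr}}}
\newcommand{\Spol}{\mathscr{S}_{\text{\rm Pol}}}

\begin{document}
\begin{center}
{\LARGE\bf Prescribed fundamental groups for actions of \vspace{0.5ex}\\
non-amenable groups with a scaling flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $G$ be a non-amenable group having a free ergodic probability measure preserving action whose amplified orbit equivalence relation carries a measure scaling flow. Examples include $\F_2\times\Z$, $\SL(3,\Z)\times\Z$ and the Baumslag-Solitar group $\operatorname{BS}(2,3)$. We prove that the fundamental groups of the II$_1$ factors $M=\rL^\infty(Z)\rtimes G$, and those of the orbit equivalence relations of $G$, are exactly the Polishable subgroups of $\R_+$. Each of them can be realized in such a way that no non-cyclic subgroup of $\R_+$ has a trace scaling action on $M\ovt\B(\ell^2(\N))$. We deduce a dichotomy for every free product of infinitely many non-trivial groups: either all its free ergodic actions have trivial fundamental group, or every Polishable subgroup of $\R_+$ occurs.
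\end{abstract}

\section{Introduction}

A free ergodic probability measure preserving (p.m.p.) action $G\actson Z$ of a countable group gives rise to a II$_1$ factor $M=\rL^\infty(Z)\rtimes G$, an orbit equivalence relation $\cR=\cR(G\actson Z)$, and their \emph{fundamental groups} $\cF(\cR)\subset\cF(M)\subset\R_+$ (\cite{MvN}). Following Popa and Vaes \cite{PV1}, we write $\Sfactor(G)$ and $\Seqrel(G)$ for the sets of all groups $\cF(M)$, respectively $\cF(\cR)$, that are obtained by varying the action of a fixed group $G$.

These sets are often small. If $G$ is infinite and amenable, they only contain $\R_+$ (\cite{OW,CFW}). If $G$ is an ICC group with property (T), the separability argument of Connes \cite{Co} shows that they only contain countable groups (see \cite[Section 6]{PV2}). If some $\ell^2$-Betti number of $G$ is finite and non-zero, then $\Seqrel(G)=\{\{1\}\}$, by Gaboriau \cite{Ga2}. For every $G$, both sets are contained in the set $\Spol$ of \emph{Polishable} subgroups of $\R_+$, i.e.\ of images of Polish groups under continuous homomorphisms (\cite[Proposition 2.1]{PV1}).

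In the opposite direction, Popa and Vaes proved in \cite[Theorem 1.1]{PV2}, extending the case of $\F_\infty$ from \cite{PV1}, that both sets are large when $G=\Gamma^{*\infty}*\Sigma$ with $\Gamma\neq\{e\}$ and $\Sigma$ infinite amenable. They contain a certain family $\Scentr\subset\Spol$, which includes all countable groups and uncountable groups of any Hausdorff dimension in $(0,1)$. The same theorem provides an action of $G$ such that $\cF(M)=\R_+$, while $M\ovt\B(\ell^2(\N))$ has no continuous trace scaling action of $\R_+$. Deprez \cite{De} later gave explicit factors with uncountable proper fundamental groups, as corners of crossed products by infinite measure preserving actions. To our knowledge, no finitely generated group $G$ was known for which $\Sfactor(G)$ contains an uncountable proper subgroup of $\R_+$.

We show that no free product structure is needed, and we compute both sets. A \emph{scaling flow} for a II$_\infty$ equivalence relation on $(X,\mu)$ is a Borel action $(\sigma_r)_{r\in\R}$ of $\R$ on $X$, by automorphisms of the relation, such that $\mu(\sigma_r(U))=\exp(r)\mu(U)$. We say that a free ergodic p.m.p.\ action \emph{has a scaling flow} if the infinite amplification of its orbit equivalence relation is isomorphic to a relation with a scaling flow.

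\begin{theorem}\label{thm.A}
Let $G$ be a non-amenable countable group and assume that some free ergodic p.m.p.\ action of $G$ has a scaling flow. Then
$$\Sfactor(G)=\Seqrel(G)=\Spol\;.$$
More precisely, for every $\cF\in\Spol$ there is a free ergodic p.m.p.\ action $G\actson Z$ such that $M=\rL^\infty(Z)\rtimes G$ and $\cR(G\actson Z)$ both have fundamental group $\cF$, and such that
$$\module:\Out\bigl(M\ovt\B(\ell^2(\N))\bigr)\to\cF$$
maps every abelian subgroup onto a cyclic group.
\end{theorem}

The last statement is optimal, because a cyclic subgroup of $\cF(M)$ always has a trace scaling action. For $\cF=\R_+$, it gives factors with fundamental group $\R_+$ on whose amplification an automorphism scaling the trace by $2$ never commutes with one scaling the trace by $3$, not even modulo inner automorphisms.

The hypothesis is easy to check in many cases. The hyperfinite II$_\infty$ relation has a scaling flow, being the Maharam extension of a type III$_1$ transformation. Hence so does every \emph{stable} action, i.e.\ every action whose orbit equivalence relation is isomorphic to its direct product with the hyperfinite II$_1$ relation. A direct product with an infinite amenable group has stable actions by \cite{OW}, and the Baumslag-Solitar groups below have stable actions by Kida \cite[Theorem 1.1]{Ki}. We thus get finitely presented, and even one-relator, examples.

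\begin{corollary}\label{cor.B}
The conclusions of Theorem \ref{thm.A} hold for every non-amenable group with a stable free ergodic p.m.p.\ action. In particular, they hold for $\Gamma\times\Sigma$ whenever $\Gamma$ is non-amenable and $\Sigma$ is infinite amenable, and for $\operatorname{BS}(m,n)$ whenever $2\leq|m|<|n|$.
\end{corollary}

Our second theorem computes the two invariants for all infinite free products. Recall that a \emph{self-coupling} of $G$ is a measure preserving action of $G\times G$ for which both factors act freely, with a fundamental domain of finite measure. Its \emph{index} is the ratio of these two measures.

\begin{theorem}\label{thm.C}
Let $G=\Gamma_1*\Gamma_2*\cdots$ be a free product of infinitely many non-trivial countable groups.
\begin{enumerate}
\item If $G$ has a self-coupling of index $\neq1$, then Theorem \ref{thm.A} applies to $G$, so that $\Sfactor(G)=\Seqrel(G)=\Spol$.
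\item Otherwise, $\Sfactor(G)=\Seqrel(G)=\{\{1\}\}$.
\end{enumerate}
The first case holds for $G=\Gamma^{*\infty}*\Sigma$ whenever $\Gamma\neq\{e\}$ and $\Sigma$ is amenable, possibly finite or trivial.
\end{theorem}

In particular, we recover and strengthen both parts of \cite[Theorem 1.1]{PV2}. The second case occurs as well, e.g.\ for $(\F_2\times\F_2)*\F_\infty$, whose second $\ell^2$-Betti number is $1$.

For $\Seqrel(G)=\Spol$ to hold, it is necessary that $G$ is non-amenable and that $\R_+\in\Seqrel(G)$. By Theorem \ref{thm.C}, these two conditions are sufficient for infinite free products. We have not been able to decide whether they are sufficient for all groups: our proof uses the flow itself, and not only the existence of automorphisms with arbitrary module. A trace scaling flow on the amplified \emph{factor} is not enough, since there are property (T) groups with McDuff crossed products, and for these $\Seqrel(G)$ consists of countable groups (\cite[Section 6]{PV2}).

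As in \cite{PV1,PV2}, we use the relative property (T) to reduce automorphisms to the centralizer of an action on an infinite measure space $Y$. In those papers, the rigid action sits in a free factor of $G$, and unwanted automorphisms are removed by adding further free generators. Neither is possible for a general $G$. In Section \ref{sec.large}, we instead place a free group action inside an extension of the given orbit equivalence relation, by means of a Poisson process of transient branching random walks. This process is modeled on random and branching interlacements (\cite{Sz,Zh}, see also \cite{Bow}). It plays the role of the Gaboriau-Lyons theorem \cite{GL}, but is compatible with uncountably many scaling automorphisms. Its points are labeled by elements of $\T^2$, in the spirit of the co-induction arguments of Ioana \cite{Io1} and Epstein \cite{Ep}. In Section \ref{sec.labels}, we show that after a further, generic extension, every automorphism of the factor preserves these labels, up to an inner automorphism. Free products are treated in Section \ref{sec.free}.

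\section{Preliminaries}

Measure spaces are standard and $\sigma$-finite, and null sets are discarded without comment. Equivalence relations are Borel, have countable classes and, unless stated otherwise, are measure preserving (m.p.). We denote by $[x]$ the class of $x$, by $[\cR]$ and $[[\cR]]$ the full group and pseudogroup, and by $\rL(\cR)$ the von Neumann algebra of $\cR$. A \emph{II$_\infty$ relation} is an ergodic relation on a non-atomic space of infinite measure. An automorphism of a II$_\infty$ relation, or of a II$_\infty$ factor, multiplies the measure, or the trace, by a constant denoted by $\module$. The fundamental group of a II$_1$ relation or factor is the range of $\module$ on its infinite amplification.

\subsection*{Extensions}

Let $\cR$ be an equivalence relation on $(X,\mu)$. Suppose that to every class $C$ we attach a standard probability space $(\Omega_C,P_C)$, in such a way that $x\mapsto(\Omega_{[x]},P_{[x]})$ is a Borel field and that the identifications between the fibers of equivalent points are Borel. The associated \emph{extension} of $\cR$ is the relation on
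$$\{(x,\omega)\mid x\in X,\ \omega\in\Omega_{[x]}\}\;,\qquad\text{with measure}\quad dP_{[x]}(\omega)\,d\mu(x)\;,$$
whose classes are the sets $C\times\{\omega\}$. Functions on $X$ and elements of $[\cR]$ lift to the extension, and we keep the same notation for the lifts.

We call \emph{$G$-relation} a II$_\infty$ relation that is stably isomorphic to $\cR(G\actson Z)$ for a free ergodic p.m.p.\ action $G\actson Z$. It is then the infinite amplification of $\cR(G\actson Z)$. An ergodic extension of a $G$-relation is again a $G$-relation, because the action of $G$ lifts to the preimage of $Z$.

\subsection*{Labeled actions}

We fix a free group $\F\subset\SL(2,\Z)$ with an infinite basis $S$, and distinct elements $a,b\in S$ such that $a$ is a hyperbolic matrix. Put $\Lambda=\langle a,b\rangle$. The action $\F\actson\T^2$ is essentially free and the transformation $a$ is mixing. View $\Z^2$ as the dual of $\T^2$. By Burger \cite{Bu}, the pair $\Z^2\subset\Z^2\rtimes\Lambda$ has the relative property (T).

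\begin{definition}
A \emph{labeled action} in an equivalence relation $\cR$ on $(X,\mu)$ is a triple $(U,\beta,f)$, where $U\subset X$ is non-negligible, $\beta:\Lambda\to[\cR|_U]$ is a homomorphism, and $f:U\to\T^2$ is a $\Lambda$-equivariant Borel map that is injective on every class of $\cR|_U$ and such that preimages of null sets are null. It is \emph{finite} if $\mu(U)<\infty$. We say that $(U,\beta,f)$ and $(U',\beta',f')$ \emph{meet} if
$$\{(x,x')\in\cR\cap(U\times U')\mid f(x)=f'(x')\}$$
is non-negligible in $\cR$.
\end{definition}

A labeled action defines a homomorphism $\pi:\Z^2\rtimes\Lambda\to\cU(1_U\rL(\cR)1_U)$, sending a character $\chi\in\Z^2$ to $\chi\circ f$ and $g\in\Lambda$ to the canonical unitary of $\beta_g$.

\begin{lemma}\label{lem.meet}
There are a finite set $J_0\subset\Z^2\rtimes\Lambda$ and $\delta_0>0$ such that two finite labeled actions $(U,\beta,f)$, $(U',\beta',f')$ in the same relation meet as soon as their homomorphisms satisfy $\|\pi(g)-\pi'(g)\|_2\leq\delta_0\,\mu(U)^{1/2}$ for all $g\in J_0$.
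\end{lemma}

\begin{proof}
Consider the unitary representation $\xi\mapsto\pi(g)\xi\pi'(g)^*$ on $\rL^2(\cR\cap(U\times U'))$ and the vector $\xi_0=1_U1_{U'}$. We have $\|\pi(g)\xi_0-\xi_0\pi'(g)\|_2\leq\|\pi(g)-\pi'(g)\|_2$ and, if $e\in J_0$, also $\|\xi_0\|_2^2\geq(1-\delta_0^2)\mu(U)$. For suitable $J_0$ and $\delta_0$, the relative property (T) provides a non-zero $\Z^2$-invariant vector. Such a vector is supported on the pairs with $f(x)=f'(x')$.
\end{proof}

\subsection*{Intertwining by bimodules}

Let $M$ be a separable II$_1$ factor, $Q\subset M$ a von Neumann subalgebra and $B\subset pMp$ an abelian von Neumann algebra generated by a group $\mathcal G$ of unitaries. Write $B\prec Q$ if there are a projection $q\in Q$, a unital normal homomorphism $\rho:B\to qQq$ and a non-zero partial isometry $v\in pMq$ with $xv=v\rho(x)$ for all $x\in B$. By Popa's theorem \cite[Theorem 2.1 and Corollary 2.3]{P2}, this fails if and only if there is a sequence $b_i\in\mathcal G$ with $\|E_Q(xb_iy)\|_2\to0$ for all $x,y\in M$.

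If $A\subset M$ is a Cartan subalgebra, $p\in A$, $B\prec A$ and $B'\cap pMp$ is a Cartan subalgebra of $pMp$, then $B'\cap pMp$ is unitarily conjugate to $Ap$ (\cite[Theorem A.1]{P1}, see \cite[Section 2]{PV2}).

\subsection*{Some probability theory}

Let $s$ be a sequence of independent uniform signs, and let $s'$ be obtained by changing each sign independently with probability $(1-\rho)/2$, where $0<\rho<1$. Bonami's hypercontractive inequality \cite{Bon} gives, for all Borel sets $E,E'$,
\begin{equation}\label{eq.bonami}
\bP(s\in E,\ s'\in E')\leq\bigl(\bP(E)\,\bP(E')\bigr)^{1/(1+\rho)}\;.
\end{equation}

Let $(W,m)$ be a non-atomic measure space and $P$ the law of the Poisson process $\Pi\subset W$ with intensity $m$. The space $\rL^2(P)$ is canonically isomorphic to $\bigoplus_{k\geq0}\rL^2_{\rm sym}(W^k)$, where $k=0$ corresponds to the constants. Mecke's formula states that for measurable $h\geq0$,
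\begin{equation}\label{eq.mecke}
\int\sum_{w\in\Pi}h(w,\Pi\setminus\{w\})\,dP(\Pi)=\iint h(w,\Pi)\,dP(\Pi)\,dm(w)\;.
\end{equation}
See \cite[Chapters 4 and 18]{LP} for both facts.

\section{Extensions whose automorphisms preserve the labels}\label{sec.labels}

The upper bound for the fundamental group comes from the following theorem. We prove it at the end of this section.

\begin{theorem}\label{thm.labels}
Let $\cR$ be a $G$-relation on $(X,\mu)$ with a labeled action $(X,\alpha,\ell)$. Assume that for every $\eps>0$, the space $X$ is a countable union of $\Lambda$-invariant sets of measure at most $\eps$. Then $\cR$ has an extension $\cR'$, on a space $X'$, with the following properties.
\begin{enumerate}
\item Every $\Lambda$-invariant function on $X'$ comes from $X$. In particular, $\cR'$ is ergodic.
\item Every automorphism of $\cR$ that preserves $\ell$ lifts to an automorphism of $\cR'$ with the same module.
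\item For every $\theta\in\Aut(\rL(\cR'))$, there is a unitary $u\in\rL(\cR')$ such that $\Ad u\circ\theta$ fixes $h\circ\ell$ for all $h\in\rL^\infty(\T^2)$.
\end{enumerate}
\end{theorem}

Fix $\cR,\alpha,\ell$ as in the theorem. The action $\alpha$ is free, because $\ell$ is equivariant. We refer to the orbits of $\alpha_a$ as \emph{lines}. Let $\cR_1$, on $(X_1,\mu_1)$, be the \emph{Bernoulli extension} of $\cR$, with fibers $[0,1]^C$. For a Borel function $\vphi:\T^2\to\{\pm1\}$, let $\cR_\vphi$, on $(X_\vphi,\mu_\vphi)$, be the \emph{sign extension} of $\cR_1$, whose fiber over a class $C$ is
\begin{equation}\label{eq.signs}
\bigl\{s:C\to\{\pm1\}\;\big|\;s(\alpha_ax)=\vphi(\ell(x))\,s(x)\ \text{for all}\ x\in C\bigr\}\;.
\end{equation}
On each line there are two possibilities for $s$. The measure on \eqref{eq.signs} chooses between them uniformly, and independently for different lines. We will take $\cR'=\cR_\vphi$ for a generic $\vphi$.

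\begin{lemma}\label{lem.inv}
For every $\vphi$, all $\Lambda$-invariant functions on $X_\vphi$ come from $X$. So, $\cR_1$ and $\cR_\vphi$ are ergodic.
\end{lemma}

\begin{proof}
View $\cR_\vphi$ as an extension of $\cR$. Its fiber over $C$ is a product of probability spaces $\Omega_O$, indexed by the lines $O\subset C$. The $\rL^2$-space of this product is the direct sum, over the finite sets $\xi$ of lines, of the spaces $\bigotimes_{O\in\xi}(\rL^2(\Omega_O)\ominus\mathbb C1)$. Let $h$ be bounded and $\Lambda$-invariant, denote by $h_\xi(x)$ the components of $h(x,\cdot)$ and put
$$w(x,O)=\sum_{\xi\ni O}|\xi|^{-1}\,\|h_\xi(x)\|_2^2\;.$$
Then $w(\alpha_gx,O)=w(x,O)$ for all $g\in\Lambda$, and $\sum_Ow(x,O)$ is the variance of $h(x,\cdot)$. Suppose that this variance is positive on a $\Lambda$-invariant set $U$ with $0<\mu(U)<\infty$.

Choose in a Borel way a base point $\psi(x,O)\in O$ for every $x$ and every line $O\subset[x]$. Define $\zeta_n\in\rL^2(\cR)$ by
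$$\zeta_n\bigl(x,\alpha_a^j\psi(x,O)\bigr)=\bigl(w(x,O)/n\bigr)^{1/2}\qquad\text{for}\ x\in U,\ 0\leq j<n\;,$$
and by $0$ elsewhere. The norm of $\zeta_n$ is non-zero and independent of $n$. Since $\psi(x,O)$ and $\psi(\alpha_gx,O)$ differ by a power of $\alpha_a$, dominated convergence shows that $(\zeta_n)$ is almost invariant for the action of $\Lambda$ on the first variable. This action is free and has a fundamental domain, obtained by enumerating the class of the second variable. So the representation is a multiple of the regular one, contradicting the non-amenability of $\Lambda$.
\end{proof}

By Lemma \ref{lem.meet} and the separability of $\rL^2(\cR_1)$, a family of finite labeled actions in $\cR_1$, no two of which meet, is countable. Fix a maximal such family $(U_i,\beta^i,f_i)$ and put, for every class $C$ of $\cR_1$,
$$L(C)=\bigcup_if_i(U_i\cap C)\;.$$
This is a countable $\Lambda$-invariant subset of $\T^2$ that does not depend on $\vphi$. The next lemma says that sign extensions create no new labels.

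\begin{lemma}\label{lem.nonew}
For every $\vphi$ and every finite labeled action $(U,\beta,f)$ in $\cR_\vphi$, we have $f(x,s)\in L([x])$ for a.e.\ $(x,s)\in U$.
\end{lemma}

\begin{proof}
First note that every finite labeled action $(V,\gamma,k)$ in $\cR_1$ satisfies $k(x)\in L([x])$ a.e. Indeed, the set where this fails is invariant, and if it were non-negligible, it could be added to our maximal family.

For $x\in X_1$ and $l\in\T^2$, let $w(x,l)$ be the probability, with respect to $s$, that $(x,s)\in U$ and $f(x,s)=l$. Put $W(C,l)=\sum_{x\in C}w(x,l)$. As $f$ is injective on classes, $W(C,l)$ is the probability that $l$ belongs to $f(U\cap(C\times\{s\}))$. This last set is $\Lambda$-invariant, so that
\begin{equation}\label{eq.W}
W(C,g\cdot l)=W(C,l)\leq1\qquad\text{for all}\ g\in\Lambda\;.
\end{equation}

{\bf Step 1.} {\it We have $W([x],f(x,s))>0$ for a.e.\ $(x,s)\in U$.} The set $U_0$ where this fails is $\beta$-invariant by \eqref{eq.W}. Suppose that it is non-negligible. For $0<\rho<1$, consider the extension of $\cR_1$ whose fibers consist of the pairs $(s,s')$, where $s'$ is obtained from $s$ by changing the sign on each line independently with probability $(1-\rho)/2$. The labeled action $(U_0,\beta,f)$ lifts to this extension in two ways, through $s$ and through $s'$. Every $\xi\in\rL^2(\cR_\vphi)$ is a function $\xi(x,x',s)$ and satisfies $\|\xi(x,x',s)-\xi(x,x',s')\|_2\to0$ as $\rho\to1$. Applying this to $\xi=\pi(g)$, $g\in J_0$, we get from Lemma \ref{lem.meet} that the two lifts meet for some $\rho<1$.

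On the other hand, fix $x\sim x'$. Given a finite Borel partition $(I_j)$ of $\T^2$, let $E_j$ be the set of $s$ with $(x,s)\in U_0$ and $f(x,s)\in I_j$. Define $E_j'$ in the same way from $x'$. By \eqref{eq.bonami} and the Cauchy-Schwarz inequality, the probability that $(x,s)$ and $(x',s')$ both lie in $U_0$ and have the same image under $f$ is at most
$$\sum_j\bigl(\bP(E_j)\,\bP(E_j')\bigr)^{1/(1+\rho)}\leq\max_j\bP(E_j)^c\;,\qquad\text{where}\quad c=\frac1{1+\rho}-\frac12>0\;.$$
By the definition of $U_0$, the distribution of $f(x,\cdot)$ on $\{s\mid(x,s)\in U_0\}$ has no atoms, so the right hand side can be made arbitrarily small. Hence the two lifts do not meet, a contradiction.

{\bf Step 2.} {\it For a.e.\ class $C$, every $l$ with $W(C,l)>0$ belongs to $L(C)$.} When $W(C,l)>0$, the function $w(\cdot,l)$ attains its maximum on $C$ at finitely many points. Let $x(C,l)$ be the first of them, for a fixed Borel linear order on $X_1$. The Borel set
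$$V_n=\{(x(C,l),l)\mid W(C,l)\geq1/n\}\subset X_1\times\T^2$$
has countable fibers over $X_1$. Equip it with the integral of the counting measures on these fibers. Since $\cR_1$ preserves $\mu_1$, transporting the mass $w(x,l)$ from $x$ to $x([x],l)$ gives
$$\int_{V_n}W\leq\int_{X_1}\sum_lw(x,l)\,d\mu_1(x)\leq\mu_\vphi(U)\;.$$
So $V_n$ has finite measure. Because $\cR_1$ is a II$_\infty$ relation, there is a Borel injection $j:V_n\to X_1$ with $j(x,l)\sim x$, and it preserves the measure. By \eqref{eq.W}, $\Lambda$ acts on $V_n$ by $(x(C,l),l)\mapsto(x(C,g\cdot l),g\cdot l)$. If $V_n$ is non-negligible, $j$ turns this action and the map $(x,l)\mapsto l$ into a finite labeled action in $\cR_1$. Step 2 now follows from the first paragraph of the proof.
\end{proof}

Denote by $\Phi$ the Polish space of all Borel functions $\T^2\to\{\pm1\}$ modulo null sets, where $d(\vphi,\vphi')$ is the measure of $\{\vphi\neq\vphi'\}$.

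\begin{lemma}\label{lem.generic}
Let $(V,\beta,f)$ be a finite labeled action in $\cR_1$ such that $f(v)\notin\ell([v])$ for all $v\in V$. Let $V_\vphi$ be the preimage of $V$ in $X_\vphi$. For all $\vphi$ in a dense $G_\delta$ subset of $\Phi$, the only $H\in\rL^2(V_\vphi)$ satisfying
\begin{equation}\label{eq.eigen}
H(\beta_av,s)=\vphi(f(v))\,H(v,s)
\end{equation}
is $H=0$.
\end{lemma}

\begin{proof}
The solutions of \eqref{eq.eigen} are the fixed vectors of the unitary $(T_\vphi H)(v,s)=\vphi(f(v))H(\beta_av,s)$. Let $\Xi$ be the space of pairs $(v,\xi)$, where $v\in V$ and $\xi$ is a finite set of lines in $[v]$, with the integral of the counting measures. Choose Borel base points $\psi(v,O)\in O$. The expansion
$$H(v,s)=\sum_\xi k(v,\xi)\prod_{O\in\xi}s(\psi(v,O))$$
identifies $\rL^2(V_\vphi)$ with the space $\rL^2(\Xi)$, which does not depend on $\vphi$. By \eqref{eq.signs}, we have for $n\geq1$,
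$$(T_\vphi^nk)(v,\xi)=k(\beta_a^nv,\xi)\prod_{l\in J_n(v,\xi)}\vphi(l)\;.$$
Here $J_n(v,\xi)$ consists of the points $a^j\cdot f(v)$, $0\leq j<n$, and of the points $\ell(x)$, where $x$ runs through the half-open segments between $\psi(v,O)$ and $\psi(\beta_a^nv,O)$ in the lines $O\in\xi$. All these points are distinct, because $\ell$ is injective on $[v]$ and $\ell([v])$ is disjoint from the orbit of $f(v)$. In particular, $|J_n(v,\xi)|\geq n$. Since preimages of null sets under $f$ and $\ell$ are null, the formula also shows that $\vphi\mapsto T_\vphi$ is strongly continuous.

Put $A_{\vphi,N}=N^{-1}\sum_{n=0}^{N-1}T_\vphi^n$. For a unit vector $k\in\rL^2(\Xi)$ and $\delta>0$, the set
$$\Phi(k,\delta)=\{\vphi\in\Phi\mid\|A_{\vphi,N}k\|^2<\delta\ \text{for some}\ N\}$$
is open. We claim that it is dense. Fix $\vphi$ and $0<\eps<1/2$. Partition $\T^2$ into squares of side $2^{-m}$ and let $\vphi_m$ be the random function obtained by changing the sign of $\vphi$ on each square independently with probability $\eps$. For fixed $(v,\xi)$ and large $m$, the points of $J_n(v,\xi)$ lie in different squares, and the expectation of $\prod_{l\in J_n(v,\xi)}\vphi_m(l)$ then has absolute value at most $(1-2\eps)^n$. By dominated convergence,
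$$\limsup_m\,\bigl|\bE\langle T_{\vphi_m}^nk,k\rangle\bigr|\leq(1-2\eps)^{|n|}\qquad\text{for all}\ n\in\Z\;.$$
It follows that $\limsup_m\bE\|A_{\vphi_m,N}k\|^2\leq(N\eps)^{-1}$. Also, $\bE\,d(\vphi,\vphi_m)=\eps$. Taking $N>\eps^{-2}$ and then $m$ large, we find $\vphi'$ with $d(\vphi,\vphi')+\|A_{\vphi',N}k\|^2<2\eps$. This proves the claim.

Intersect the sets $\Phi(k,1/j)$ over all $j\geq1$ and all $k$ in a countable dense set of unit vectors. If $\vphi$ lies in the intersection and $T_\vphi H=H$, the equality $\langle H,k\rangle=\langle H,A_{\vphi,N}k\rangle$ shows that $H=0$.
\end{proof}

The last lemma allows us to pass from the factor to the equivalence relation. Its proof is a variant of Popa's mixing argument \cite[Theorem 3.1]{P2}; compare \cite[Section 5]{PV2}.

\begin{lemma}\label{lem.cartan}
Let $G\actson Z$ be a free ergodic p.m.p.\ action of an infinite group. Put $A=\rL^\infty(Z\times([0,1]^\N)^G)$ and $M=A\rtimes G$, for the diagonal product with the Bernoulli action. Let $p\in A$ be a non-zero projection and $\pi:\Z^2\rtimes\Lambda\to\cU(pMp)$ a homomorphism such that $D=\pi(\Z^2)'\cap pMp$ is a Cartan subalgebra of $pMp$. Then $D$ is unitarily conjugate to $Ap$.
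\end{lemma}

\begin{proof}
Let $B\subset pMp$ be generated by $\pi(\Z^2)$. It suffices to prove that $B\prec A$. Assume the contrary and take $b_i\in\cU(B)$ with $\|E_A(xb_iy)\|_2\to0$ for all $x,y\in M$.

Put $A_n=\rL^\infty(Z\times([0,1]^n)^G)$ and $M_n=A_n\rtimes G$. These are proper subfactors with dense union. The positive definite functions $g\mapsto\|E_{M_n}(\pi(g))\|_2^2$ converge pointwise to $\tau(p)$, hence uniformly on $\Z^2$. So $B\prec M_n$ for some $n$. Take the corresponding $\rho:B\to qM_nq$ and $v$. The element $z=E_{M_n}(v^*v)$ commutes with $\rho(B)$, and we may assume that its support is $q$. Put $w_i=\rho(b_i)$. For $y\in M_n$, we have $E_{A_n}(w_izy)=E_{A_n}(v^*b_ivy)\to0$ in $\|\cdot\|_2$. As $zM_n$ is dense in $qM_n$, we get that $\|E_{A_n}(w_iu_g^*)\|_2\to0$ for all $g\in G$.

Let $d,d'$ be bounded functions of mean zero that only depend on the Bernoulli coordinates not used in $A_n$. Because the Bernoulli action is mixing,
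$$\|E_{M_n}(d'w_id)\|_2^2=\sum_{g\in G}|\tau(d'u_gdu_g^*)|^2\,\|E_{A_n}(w_iu_g^*)\|_2^2\to0\;.$$
The spaces $dM_n$ span a dense subspace of $\rL^2(M)\ominus\rL^2(M_n)$. Therefore $\langle w_i\xi w_i',\xi\rangle\to0$ for every $\xi\perp\rL^2(M_n)$ and every bounded sequence $w_i'\in M_n$. Taking $\xi=x-E_{M_n}(x)$, we conclude that every $x\in qMq$ satisfying $w_ixw_i'=x$ for such a sequence belongs to $M_n$.

This first gives $\rho(B)'\cap qMq\subset M_n$. So $v^*v=q$ and, since $vv^*\in D$, the algebra $v^*Dv$ is a Cartan subalgebra of $qMq$ that contains $\rho(B)$ and lies in $M_n$. If $x\in\cU(qMq)$ normalizes $v^*Dv$, we can take $w_i'=x^*w_i^*x$ and find that $x\in M_n$. Thus $qMq=qM_nq$, which is impossible for a proper subfactor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.labels}]
The sets $V_i=\{v\in U_i\mid f_i(v)\notin\ell([v])\}$ are $\beta^i$-invariant. By Baire's theorem, take $\vphi$ satisfying the conclusion of Lemma \ref{lem.generic} for all the non-negligible $V_i$. Put $\cR'=\cR_\vphi$. Property 1 is Lemma \ref{lem.inv}. An automorphism of $\cR$ preserving $\ell$ commutes with $\alpha$, since $\ell$ is equivariant and injective on classes. So it induces isomorphisms between the fibers of the extension, and property 2 follows.

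Write $N=\rL(\cR_\vphi)$ and $A=\rL^\infty(X_\vphi)$, and let $\theta\in\Aut(N)$. We can also view $\cR_\vphi$ as the Bernoulli extension of the sign extension of $\cR$. The latter is ergodic by Lemma \ref{lem.inv}, hence a $G$-relation. So $A\subset N$ is the infinite amplification of an inclusion as in Lemma \ref{lem.cartan}. Let $q\in A$ be the projection of a non-negligible $\Lambda$-invariant set, and $\pi_0$ the homomorphism into $\cU(qNq)$ given by $\alpha$ and $\ell$. Because $\ell$ is injective on classes, $\pi_0(\Z^2)'\cap qNq=Aq$. If $q$ is small enough, Lemma \ref{lem.cartan} applies to a unitary conjugate of $\theta\circ\pi_0$. Thus $\theta(A)$ and $A$ have conjugate corners. Using partial isometries that normalize $\theta(A)$, respectively $A$, to partition $1$ into copies of these corners, we see that $\theta(A)$ and $A$ are unitarily conjugate.

So we may assume that $\theta(h)=h\circ\Delta$ for all $h\in A$, where $\Delta$ is an automorphism of $\cR_\vphi$. The labeled action $(X_\vphi,\Delta^{-1}\alpha\Delta,\ell\circ\Delta)$ is a countable union of finite ones. By Lemma \ref{lem.nonew},
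\begin{equation}\label{eq.inL}
\ell([\Delta(x,s)])\subset L([x])\qquad\text{for a.e.}\ (x,s)\;.
\end{equation}
Fix $i$. For $v\in V_i$, define $H(v,s)=s'(x')$ if the class of $\Delta(v,s)$ contains a point $(x',s')$ with $\ell(x')=f_i(v)$, and $H(v,s)=0$ otherwise. Such a point is unique. When $v$ is replaced by $\beta^i_av$, the class does not change and $(x',s')$ is replaced by $(\alpha_ax',s')$. By \eqref{eq.signs}, $H$ satisfies \eqref{eq.eigen}. Hence $H=0$.

This means that $\ell([\Delta(x,s)])$ contains none of the labels $f_i(v)$ with $v\in V_i\cap[x]$. Together with \eqref{eq.inL}, we get $\ell([\Delta(x,s)])\subset\ell([x])$. The same applies to $\Delta^{-1}$, so that equality holds. There is therefore a unique $\iota\in[\cR_\vphi]$ with $\ell\circ\Delta=\ell\circ\iota$. Composing $\theta$ with the inner automorphism that acts on $A$ by $h\mapsto h\circ\iota^{-1}$, we obtain property 3.
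\end{proof}

\section{Groups $G$ for which $\Sfactor(G)$ contains all Polishable groups}\label{sec.large}

In this section we prove Theorem \ref{thm.A}, in the following form.

\begin{theorem}\label{thm.large}
Let $G$ be non-amenable, let $G\actson X_0$ be a free ergodic p.m.p.\ action having a scaling flow, and let $\cF\in\Spol$. There is a free ergodic p.m.p.\ action $G\actson Z$, having $G\actson X_0$ as a quotient, such that $M=\rL^\infty(Z)\rtimes G$ and $\cR(G\actson Z)$ have fundamental group $\cF$ and such that $\module$ maps every abelian subgroup of $\Out(M\ovt\B(\ell^2(\N)))$ onto a cyclic group.
\end{theorem}

We start by realizing $\cF$ through a centralizer. The lemma below combines product measures in the style of Aaronson and Nadkarni \cite{AN}, the affine compensation of the module used in \cite{PV1}, and the idea of covering an abelian Polish group by a subgroup of $\ell^1$ (cf.\ \cite{GP}). A Heisenberg type extension takes care of the abelian subgroups.

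\begin{lemma}\label{lem.Y}
Let $\cF\in\Spol$. There are an ergodic m.p.\ action of $\F$ on a non-atomic infinite measure space $(Y,\eta)$, trivial on $\Lambda$, a homomorphism $q:\F\to\R$ and a Borel map $\kappa:Y\to\R$ with $\kappa(g\cdot y)=\kappa(y)+q(g)$, such that the group $\cC$ of non-singular automorphisms of $Y$ commuting with $\F$ has the following properties.
\begin{enumerate}
\item For every $r\in\log\cF$, there is $\gamma\in\cC$ with $\module\gamma=\exp(r)$ and $\kappa\circ\gamma=\kappa+r$.
\item We have $\module(\cC)=\cF$, and $\module$ maps abelian subgroups of $\cC$ onto cyclic groups.
\end{enumerate}
\end{lemma}

\begin{proof}
The Polish topology of $\log\cF$ is given by a complete invariant metric $\|t-t'\|$, and we may assume that $\|t\|\geq|t|$. Let $(t_n)$ list a countable dense subset, with every element repeated infinitely often. Let $L_n$ be the smallest integer with $L_n\geq(\|t_n\|+2^{-n})^{-1}$, and put
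$$\cA=\Bigl\{k\in\Z^\N\;\Big|\;\sum_n|k_n|/L_n<\infty\Bigr\}\;.$$
If $L_n\geq2$, then $\|t_n\|\leq2/L_n$. For $k\in\cA$, there are only finitely many $n$ with $L_n=1$ and $k_n\neq0$. So $\chi(k)=\sum_nk_nt_n$ converges absolutely in $\log\cF$. By successive approximation, every element of $\log\cF$ is of the form $\sum_jt_{n_j}$ with $n_1<n_2<\cdots$ and $\sum_j\|t_{n_j}\|<\infty$. As $1/L_n\leq\|t_n\|+2^{-n}$, we conclude that $\chi(\cA)=\log\cF$.

Put $I_n=\{0,\ldots,L_n-1\}$. Let $\nu_n$ be the measure on $\Z$ with $\nu_n(\{j\})$ proportional to $\exp(jt_n)$ and $\nu_n(I_n)=1$. Since $(L_n-1)|t_n|\leq1$, the points of $I_n$ have mass between $1/(3L_n)$ and $3/L_n$. Let $\nu$ be the restricted product of the $\nu_n$: it is carried by the union of the sets $\Z^m\times\prod_{n>m}I_n$ and is the product measure on each of them.

For $k\in\Z^\N$, put $I_n'=I_n\cap(I_n-k_n)$. Up to a factor $3$, the number $\nu_n(I_n\setminus I_n')$ equals $\min(1,|k_n|/L_n)$. If $k\notin\cA$, the Borel-Cantelli lemma shows that a.e.\ $j\in\Z^\N$ has $j_n+k_n\notin I_n$ infinitely often. The translate of $\nu$ by $k$ is then singular to $\nu$. If $k\in\cA$, the union of the sets $\Z^m\times\prod_{n>m}I_n'$ and its translate by $k$ are both conull. Comparing product sets, we find that
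\begin{equation}\label{eq.scale}
\nu(U+k)=\exp(\chi(k))\,\nu(U)\qquad\text{for all}\ k\in\cA\ \text{and all Borel sets}\ U\;.
\end{equation}

Let $K=\T^{\N\times\N}$ and define the group $H=\Z^\N\times K$ by
$$(k,z)(k',z')=(k+k',\,zz'c(k,k'))\;,\qquad c(k,k')_{m,n}=\exp(ik_mk_n')\;.$$
Equip $H$ with the product of $\nu$ and the Haar measure, and $Y=H\times\R\times\R$ with the product of this and the Lebesgue measures. Let $\delta_n\in\Z^\N$ be the $n$-th basis vector. We let $a,b$ act trivially on $Y$, and let the other elements of $S$ act by the transformations sending $(h,u,r)$ to
$$\bigl(h\,(\delta_n,1),\exp(-t_n)u,r\bigr)\;,\qquad\bigl(h\,(0,z),u,r\bigr)\;,\qquad(h,u+u_0,r+r_0)\;,$$
where $n\in\N$, $z$ runs through a countable dense subset of $K$, and $u_0,r_0\in\Q$. By \eqref{eq.scale}, the action is measure preserving. An invariant function does not depend on the coordinates in $K\times\R\times\R$, and is then constant by Kolmogorov's zero-one law. Put $\kappa(h,u,r)=r$, which determines $q$. For $k\in\cA$, the map $\gamma(h,u,r)=((k,1)h,u,r+\chi(k))$ gives property 1.

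Let $\Delta\in\cC$ and write $\Delta(h,u,r)=(h',u',r')$. The functions $h'h^{-1}$ and $r'-r$ are $\F$-invariant, hence constant. The function $u'-u$ is invariant under the rational translations, hence only depends on $h$. Write $h'h^{-1}=(k_\Delta,z_\Delta)$. As $\Delta$ is non-singular, $k_\Delta\in\cA$, and $\module\Delta=\exp(\chi(k_\Delta))\in\cF$ by \eqref{eq.scale}.

The map $\Delta\mapsto(k_\Delta,z_\Delta)$ is a homomorphism from $\cC$ to $H$. Two elements $(k,z),(k',z')$ commute only if $k_mk_n'=k_m'k_n$ for all $m,n$, because $2\pi$ is irrational. Let $\cA_0\subset\cA$ be the image of an abelian subgroup of $\cC$. If some $k\in\cA_0$ has $k_m\neq0$, it follows that $k'\mapsto k_m'$ is injective on $\cA_0$. So $\cA_0$ is cyclic, and property 2 is proved.
\end{proof}

For the rest of the section, fix $G\actson X_0$ and $\cF$ as in Theorem \ref{thm.large}, and $Y,q,\kappa$ as in Lemma \ref{lem.Y}. Note that $q(a)=0$. Let $\cR$ on $(X,\mu)$ be the infinite amplification of $\cR(G\actson X_0)$, with scaling flow $\sigma$. We view $X_0\subset X$ as a subset of measure $1$ and write $\mu_0=\mu|_{X_0}$. Fix $\psi_1,\psi_2,\ldots\in[\cR]$ whose graphs cover $\cR$. Let $\F$ act on $\Omega=X_0^\F$ by $(h\cdot\omega)_g=\omega_{gh}$.

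The next lemma constructs a transient branching random walk. This is the only place where the non-amenability of $G$ is used.

\begin{lemma}\label{lem.walk}
There is an $\F$-invariant probability measure $\bP$ on $\Omega$ with the following properties.
\begin{enumerate}
\item The coordinate $\omega_e$ has distribution $\mu_0$, and a.s.\ $\sigma_{q(g)}(\omega_g)\sim\omega_e$ for all $g\in\F$.
\item For a.e.\ $x\in X_0$, we have $\sum_{x'\sim x}K(x,x')^2<\infty$, where
$$K(x,x')=\sum_{g\in\F}\bP\bigl(\sigma_{q(g)}(\omega_g)=x'\;\big|\;\omega_e=x\bigr)\;.$$
\item The transformation $a$ of $(\Omega,\bP)$ is ergodic.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two probability measures that are absolutely continuous with respect to $\mu$ have a coupling carried by $\cR$. Indeed, transport as much mass as possible along $\psi_1$, then as much of the remaining mass as possible along $\psi_2$, and so on. The two measures left at the end have the same mass, and the image of the first under every $\psi_i$ is singular to the second. By ergodicity, they vanish. So for every $r\in\R$ there is a probability measure $\varrho_r$ on $X_0\times X_0$, with both marginals $\mu_0$, carried by the pairs with $x\sim\sigma_r(x')$. We take for $\varrho_0$ the diagonal measure.

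Choose $\eps_s>0$ with $\sum_{s\in S}\eps_s<1/2$, and put $\eps_{s^{-1}}=\eps_s$. Because $G$ is non-amenable, a symmetric probability measure on $G$ with full support has norm strictly less than $1$ in the regular representation. Taking convolution powers, we find such measures $\lambda_s$ of norm at most $\eps_s$. Let $\bP$ be the law of the Markov chain indexed by the tree with edges $\{g,sg\}$, $g\in\F$, $s\in S$, in which $(\omega_g,\omega_{sg})$ is distributed as $(x,h\cdot x')$, where $(x,x')$ has law $\varrho_{q(s)}$ and $h\in G$ is independent with law $\lambda_s$. This measure is $\F$-invariant and satisfies property 1.

Let $\cH_r$ be the $\rL^2$-space of $\{(x,x')\in X_0\times X\mid\sigma_r(x)\sim x'\}$, for $\mu_0$ in the variable $x$ and the counting measure in $x'$. For $s\in S\cup S^{-1}$, define
$$P_s:\cH_{r+q(s)}\to\cH_r\;:\;(P_s\xi)(x,x')=\bE\bigl(\xi(\omega_s,x')\;\big|\;\omega_e=x\bigr)\;.$$
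For fixed $x'$, the variable $x$ runs through one free $G$-orbit. So the representation of $G$ on $\cH_r$, through the first variable, is a multiple of the regular representation. For $s\in S$, the operator $P_s$ is the composition of the average with respect to $\lambda_s$ and of the conditional expectation given by $\varrho_{q(s)}$, which is a contraction by Jensen's inequality. Hence $\|P_s\|\leq\eps_s$. The same bound holds for the adjoint $P_{s^{-1}}$.

If $g=s_n\cdots s_1$ is reduced, the term of $K$ indexed by $g$ equals $P_{s_1}\cdots P_{s_n}\xi_g$, where the unit vector $\xi_g\in\cH_{q(g)}$ is the indicator function of $\{x'=\sigma_{q(g)}(x)\}$. The norm of $K$ in $\cH_0$ is thus at most $\sum_{n\geq0}(2\sum_{s\in S}\eps_s)^n<\infty$, proving property 2.

The stationary Markov chain $(\omega_{a^n})_{n\in\Z}$ is the $\lambda_a$-random walk on $X_0$. It is ergodic, since $G\actson X_0$ is ergodic. Given this chain, the branches attached to the vertices $a^n$ are independent, and the law of each branch only depends on $\omega_{a^n}$. So $a\actson(\Omega,\bP)$ is a quotient of the product of an ergodic transformation and a Bernoulli shift, proving property 3.
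\end{proof}

\begin{lemma}\label{lem.poisson}
There are a $G$-relation $\widehat\cR$ on a space $\widehat X$, coming from an action of $G$ that has $X_0$ as a quotient, a homomorphism $\alpha:\F\to[\widehat\cR]$ and an $\F$-equivariant measure preserving map $\widehat X\to Y\times\T^2$, with second component $\ell$, such that the following holds.
\begin{enumerate}
\item The map $\ell$ is injective on the classes of $\widehat\cR$.
\item Every $\Lambda$-invariant function on $\widehat X$ comes from $Y$.
\item Every element of $\cF$ is the module of an automorphism of $\widehat\cR$ that preserves $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf The Poisson process.} Let $\F$ act diagonally on $T=Y\times\Omega\times\T^2$, preserving the product measure $m$. Define
$$p:T\to X\;:\;p(y,\omega,l)=\sigma_{\kappa(y)}(\omega_e)\;.$$
For $t=(y,\omega,l)$, we have $p(g\cdot t)=\sigma_{\kappa(y)}(\sigma_{q(g)}(\omega_g))$. By Lemma \ref{lem.walk} and Fubini's theorem, after discarding an invariant null set we may assume that the action is free, that $p$ maps every orbit into a single class of $\cR$, and that $p$ is finite-to-one on every orbit.

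Preimages of null sets under $p$ are null. So there is an essentially unique disintegration $m=\int_Xm_x\,d\mu(x)$ into $\sigma$-finite measures $m_x$ on $p^{-1}(x)$. For a class $C$, put $m_C=\sum_{x\in C}m_x$. Since $\cR$ preserves $\mu$, we have for all Borel functions $h\geq0$,
$$\int_X\int h(x,t)\,dm_{[x]}(t)\,d\mu(x)=\int_T\sum_{x\sim p(t)}h(x,t)\,dm(t)\;.$$
The right hand side does not change when $\F$ acts on the variable $t$. Hence $m_C$ is $\F$-invariant for a.e.\ $C$. The action of $\F$ on $p^{-1}([x])$ has a fundamental domain depending in a Borel way on $x$: given an orbit, take the first $i$ such that it meets $p^{-1}(\psi_i(x))$, and then the first point of this finite intersection for a fixed Borel linear order. So $W_C=p^{-1}(C)/\F$ is a standard measure space, whose measure does not depend on the fundamental domain. It is non-atomic, because $m_C$ is a product with the Haar measure of $\T^2$.

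Let $P_C$ be the law of the Poisson process $\Pi\subset W_C$. This defines an extension of $\cR$, on a space $\widetilde X$ of pairs $(x,\Pi)$. Put
$$\widehat X=\{(t,\Pi)\mid t\in T,\ (p(t),\Pi)\in\widetilde X,\ \F\cdot t\in\Pi\}\;.$$
The map $(t,\Pi)\mapsto(p(t),\Pi)$ is countable-to-one. Equip $\widehat X$ with the integral of the counting measures on its fibers, and with the pullback $\widehat\cR$ of the relation on $\widetilde X$. Thus $\widehat\cR$ is measure preserving, and two points are equivalent if and only if they have the same $\Pi$. Put $\alpha_g(t,\Pi)=(g\cdot t,\Pi)$.

Write $\Pi'=\Pi\setminus\{\F\cdot t\}$. Applying \eqref{eq.mecke} and summing over the translates of a fundamental domain, we find that in the coordinates $(t,\Pi')$ the measure on $\widehat X$ is
\begin{equation}\label{eq.palm}
dP_{[p(t)]}(\Pi')\,dm(t)\;.
\end{equation}
In these coordinates, $\alpha$ only acts on $t$. In particular, $\widehat X\to T\to Y\times\T^2$ is equivariant and measure preserving.

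{\bf Property 1.} Given $t$, the set of points of $p^{-1}([p(t)])$ with the same third coordinate as $t$ is negligible for $m_{[p(t)]}$. By \eqref{eq.palm}, a.s.\ no orbit in $\Pi'$ contains such a point. Neither does $\F\cdot t$, apart from $t$ itself, because $\F\actson\T^2$ is essentially free.

{\bf Property 2.} For $x'\in C$, let $W_C(x')\subset W_C$ be the set of orbits that meet $p^{-1}(x')$. We claim that for a.e.\ $C$ and every integrable function $w\geq0$ on $W_C$,
\begin{equation}\label{eq.decay}
\int_{W_C(x')}w\;\to\;0\qquad\text{as $x'$ leaves the finite subsets of $C$.}
\end{equation}
Since $p$ only depends on $(y,\omega_e)$, there is a finite measure $m_C'$, equivalent to $m_C$, whose density only depends on $(y,\omega_e)$. Under $m_C'$, the conditional law of $\omega$ given $(y,\omega_e)$ is still $\bP(\,\cdot\mid\omega_e)$. The conditional probability that $\F\cdot t\in W_C(x')$ is at most $K(\omega_e,\sigma_{-\kappa(y)}(x'))$, which tends to $0$ by Lemma \ref{lem.walk}. By dominated convergence, $m_C'(\{t\mid\F\cdot t\in W_C(x')\})\to0$. The claim follows by absolute continuity.

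Let now $h(t,\Pi')$ be a bounded $\alpha_a$-invariant function. Denote by $h_k(t)\in\rL^2_{\rm sym}(W_{[p(t)]}^k)$ the components of $h(t,\cdot)$, so that $h_k(a\cdot t)=h_k(t)$. Fix $k\geq1$ and let $w_t$ be the function on $W_{[p(t)]}$ obtained by integrating $|h_k(t)|^2$ over all but one variable. Put
$$u_i(t)=\int_{W_{[p(t)]}(\psi_i(p(t)))}w_t\;.$$
For a.e.\ $t$, the sequence $\psi_i(p(a^n\cdot t))$ leaves every finite set. Since $w_{a^n\cdot t}=w_t$, it follows from \eqref{eq.decay} that $u_i(a^n\cdot t)\to0$. As $a$ acts trivially on $Y$, the space $T$ is a countable union of $a$-invariant sets of finite measure, and Poincar\'e recurrence gives $u_i=0$. Since this holds for all $i$, we get $w_t=0$, and so $h_k=0$. Hence $h$ only depends on $t$. Finally, $a$ is ergodic on $\Omega$ and mixing on $\T^2$, so that $h$ only depends on $y$.

Because $\F\actson Y$ is ergodic, we conclude that $\widehat\cR$ is ergodic. By construction, it is stably isomorphic to the orbit equivalence relation of the free, finite measure preserving action of $G$ on $\{(x,\Pi)\mid x\in X_0,\ \Pi\neq\emptyset\}$. So it is a $G$-relation of the required form.

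{\bf Property 3.} Let $r\in\log\cF$ and take $\gamma$ as in Lemma \ref{lem.Y}. Let $\gamma$ act on the first coordinate of $T$. It commutes with $\F$ and satisfies $p\circ\gamma=\sigma_r\circ p$. Since $\gamma$ and $\sigma_r$ multiply $m$ and $\mu$ by the same constant, uniqueness of the disintegration gives $\gamma_*m_x=m_{\sigma_r(x)}$ for a.e.\ $x$. So $\gamma$ induces measure \emph{preserving} isomorphisms $W_C\to W_{\sigma_r(C)}$ and sends $P_C$ to $P_{\sigma_r(C)}$. Then $(t,\Pi)\mapsto(\gamma(t),\gamma(\Pi))$ is an automorphism of $\widehat\cR$ that preserves $\ell$. By \eqref{eq.palm}, its module is $\exp(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.large}]
Take $\widehat\cR,\alpha,\ell$ from Lemma \ref{lem.poisson}. As $Y$ is non-atomic and $\Lambda$ acts trivially on it, Theorem \ref{thm.labels} applies and provides an ergodic extension $\cR'$ on $X'$. It is the infinite amplification of $\cR(G\actson Z)$ for a free ergodic p.m.p.\ action having $X_0$ as a quotient. Put $M=\rL^\infty(Z)\rtimes G$ and $N=\rL(\cR')\cong M\ovt\B(\ell^2(\N))$. By Lemma \ref{lem.poisson}(3) and Theorem \ref{thm.labels}(2),
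$$\cF\subset\cF(\cR(G\actson Z))\subset\cF(M)\;.$$

Write $A=\rL^\infty(X')$ and $B=\{h\circ\ell\mid h\in\rL^\infty(\T^2)\}$, so that $B'\cap N=A$. Let $\theta\in\Aut(N)$. By Theorem \ref{thm.labels}(3), some $\Ad u\circ\theta$ is the identity on $B$. It then normalizes $A$, and $u$ is unique up to a unitary of $A$. So the automorphism $\Delta_\theta$ of $\cR'$ given by $(\Ad u\circ\theta)(h)=h\circ\Delta_\theta^{-1}$, $h\in A$, only depends on the class of $\theta$ in $\Out(N)$, and $\theta\mapsto\Delta_\theta$ is a homomorphism.

We have $\ell\circ\Delta_\theta=\ell$. For $g\in\F$, the points $\Delta_\theta(\alpha_gx)$ and $\alpha_g\Delta_\theta(x)$ are equivalent and have the same label, hence are equal. So $\Delta_\theta$ commutes with $\F$. In particular, it normalizes the algebra of $\Lambda$-invariant functions, which equals $\rL^\infty(Y)$ by Theorem \ref{thm.labels}(1) and Lemma \ref{lem.poisson}(2). Thus $\Delta_\theta$ induces an element of $\cC$. Since $X'\to Y$ is measure preserving, this element has the same module as $\theta$.

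We have factored $\module:\Out(N)\to\R_+$ through $\module:\cC\to\R_+$. Lemma \ref{lem.Y}(2) now gives both $\cF(M)\subset\cF$ and the statement about abelian subgroups.
\end{proof}

Theorem \ref{thm.A} follows from Theorem \ref{thm.large} and \cite[Proposition 2.1]{PV1}.

\section{$\Sfactor(G)$ for infinite free products}\label{sec.free}

We deduce Theorem \ref{thm.C} from the following result.

\begin{theorem}\label{thm.flow}
Let $G=\Gamma_1*\Gamma_2*\cdots$ with all $\Gamma_n\neq\{e\}$. If $G$ has a self-coupling of index $\neq1$, then some free ergodic p.m.p.\ action of $G$ has a scaling flow.
\end{theorem}

We refer to \cite{Ga1} for free products of equivalence relations, treeings and their cost, and write $\langle\Psi\rangle$ for the relation generated by a treeing $\Psi$. Two standard moves turn a free product decomposition into another decomposition of the same relation, as one checks on reduced words. First, given one free factor, each of the other factors may be conjugated by an element of its full group. Second, given free factors $\cE$ and $\langle\Psi\rangle$, one may \emph{slide} $\Psi$ along $\cE$. This means that every $\psi\in\Psi$ is replaced by $e_1\psi e_2$, where $e_1,e_2\in[[\cE]]$, the range of $e_2$ is the domain of $\psi$, and the domain of $e_1$ is the range of $\psi$. We use these moves in the spirit of Hjorth \cite{Hj}.

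\begin{lemma}\label{lem.absorb}
Let $G=\Gamma_1*\Gamma_2*\cdots$ with all $\Gamma_n\neq\{e\}$ and let $G\actson(Z,\mu)$ be a free p.m.p.\ action, not necessarily ergodic. If $\cR=\cR(G\actson Z)*\cT$, where $\cT$ is an ergodic treeable p.m.p.\ relation, then $\cR$ is the orbit equivalence relation of a free p.m.p.\ action of $G$.
\end{lemma}

\begin{proof}
Write $\cR_n=\cR(\Gamma_n\actson Z)$. Choose $g_n\in\Gamma_n\setminus\{e\}$ and $E_n\subset Z$ with $\mu(E_n)=1/3$ and $g_nE_n\cap E_n=\emptyset$. This is possible because a maximal set disjoint from its image under $g_n$ has measure at least $1/3$.

Let $(A_n,B_n)$, for $n$ odd, be dense among the pairs of disjoint sets with $\mu(A)=\mu(B)\leq1/3$. As $\cT$ is ergodic, we can conjugate the action of $\Gamma_n$ by an element of $[\cT]$ so that $g_nA_n=B_n$. After doing so for all odd $n$, let $\cE$ be the free product of the $\cR_n$ with $n$ odd. An $\cE$-invariant set $U$ satisfies $\mu(U\cap A)=\mu(U\cap B)$ for all pairs $(A,B)$ as above. Hence $\cE$ is ergodic.

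For $n$ even, let $\cR_n^0$ be the relation that equals $\cR_n$ on $Z\setminus E_n$ and is trivial on $E_n$. Then $\cR_n=\cR_n^0*\langle g_n|_{E_n}\rangle$. Therefore
$$\cR=\cE*\langle\Psi\rangle*\cR_2^0*\cR_4^0*\cdots\;,$$
where $\Psi$ consists of a treeing of $\cT$ and of all $g_n|_{E_n}$ with $n$ even. Since $\Psi$ has infinite cost, we can cut its elements into pieces and distribute these over families of cost $1/3$, one for each even $n$. Slide the pieces of the $n$-th family along the ergodic relation $\cE$, so that their domains partition $E_n$ and their ranges partition $g_nE_n$. They then form a single partial isomorphism $\psi_n:E_n\to g_nE_n$.

Now $\cR$ is the free product of $\cE$ and the relations $\cR_n^0*\langle\psi_n\rangle$, $n$ even. Each of the latter is the image of $\cR_n$ under the m.p.\ bijection that equals $\psi_n^{-1}g_n$ on $E_n$ and the identity elsewhere. So it is generated by a free action of $\Gamma_n$. Altogether, we obtain a free action of $G$ generating $\cR$.
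\end{proof}

\begin{lemma}\label{lem.coupling}
If a countably infinite group $G$ has a self-coupling of index $\neq1$, there is a free p.m.p.\ action $G\actson Z$, not necessarily ergodic, and an automorphism of the infinite amplification of $\cR(G\actson Z)$ that multiplies the measure by a constant $\exp(c)$ with $c>0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the coupling. Taking its product with a free p.m.p.\ action, we may assume that $G\times G$ acts freely. For a p.m.p.\ action $G\actson Z$, let $I_1(Z)$ be the quotient of $\Omega\times Z$ by the diagonal action of the second factor, with normalized measure and with the action of the first factor. Define $I_2(Z)$ by exchanging the two factors. The iterates of $I_j$ on the one point space form a projective system. Its limit $Z_j$ is a free p.m.p.\ $G$-space satisfying $I_j(Z_j)\cong Z_j$.

Let $G\times G$ act on $\Omega\times Z_1\times Z_2$ by $(g,h)\cdot(\omega,z_1,z_2)=((g,h)\cdot\omega,h\cdot z_1,g\cdot z_2)$. The quotients by the two factors are the $G$-spaces $I_1(Z_1)\times Z_2$ and $Z_1\times I_2(Z_2)$. Both are isomorphic to $Z=Z_1\times Z_2$. The orbit equivalence relation of $G\times G$ is thus identified in two ways with the infinite amplification of $\cR(G\actson Z)$, and the two normalizations of the measure differ by the index of $\Omega$. Composing one identification with the inverse of the other proves the lemma.
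\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.flow}]
Take $Z$ and $c$ as in Lemma \ref{lem.coupling}. Let $\cS$ be the non-singular equivalence relation on $Z\times\N$ generated by the amplification of $\cR(G\actson Z)$ and the scaling automorphism.

We use the following result of \cite{IPP,To}, as stated in \cite[Theorem 2.4]{PV1}. If $\mathcal V$ is a countable set of essentially fixed point free, non-singular partial automorphisms of a non-atomic probability space, then for a generic m.p.\ automorphism $\vartheta$, all non-empty alternating words in $\mathcal V$ and $\vartheta\mathcal V\vartheta^{-1}$ are essentially fixed point free. Applying this with an equivalent probability measure, we find an ergodic type III$_1$ transformation $t$ of $Z\times\N$ such that $\cS$ and $t$ generate the free product $\cS*\langle t\rangle$.

Pass to the Maharam extensions $\widetilde\cS$ and $\widetilde t$ on $X=Z\times\N\times\R$, where $\R$ carries the measure $\exp(r)\,dr$. They generate the m.p.\ relation $\cR=\widetilde\cS*\langle\widetilde t\,\rangle$. The transformation $\widetilde t$ is ergodic, because $t$ is of type III$_1$. So $\cR$ is a II$_\infty$ relation, and translation in the last coordinate is a scaling flow for $\cR$.

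The set $X_0=Z\times\{1\}\times[0,c)$ has finite measure and meets every class of $\widetilde\cS$. The restriction $\widetilde\cS|_{X_0}$ is the orbit equivalence relation of the free action of $G$ on the first coordinate. Choose a Borel retraction $\rho:X\to X_0$ whose graph lies in $\widetilde\cS$. Replacing every edge $(x,\widetilde t(x))$ by $(\rho(x),\rho(\widetilde t(x)))$, we get a treeing of a relation $\cT$ on $X_0$ such that
$$\cR|_{X_0}=\widetilde\cS|_{X_0}*\cT\;.$$
Indeed, these edges and $\widetilde\cS|_{X_0}$ generate $\cR|_{X_0}$, and a reduced cycle formed by them would give a reduced cycle in $\widetilde\cS*\langle\widetilde t\,\rangle$. If $U\subset X_0$ is $\cT$-invariant, then $\rho^{-1}(U)$ is $\widetilde t$-invariant. So $\cT$ is ergodic. By Lemma \ref{lem.absorb}, $\cR|_{X_0}$ is generated by a free action of $G$, which is the required action.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
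The group $G$ is non-amenable, so that case 1 follows from Theorems \ref{thm.flow} and \ref{thm.A}.

If $G\actson Z$ is free, ergodic and p.m.p., every element of $\cF(\cR(G\actson Z))$ is the index of a self-coupling of $G$ (\cite[Theorem 3.3]{Fu}). By Ioana's theorem \cite[Theorem 1.1]{Io2}, which applies to all free products $G_1*G_2$ with $|G_1|\geq2$ and $|G_2|\geq3$, the factor $\rL^\infty(Z)\rtimes G$ has a unique Cartan subalgebra up to unitary conjugacy. It therefore has the same fundamental group as $\cR(G\actson Z)$. This proves case 2.

Indices multiply under composition of couplings, so that having a self-coupling of index $\neq1$ is invariant under measure equivalence. For amenable $\Sigma$, the group $\Gamma^{*\infty}*\Sigma$ is measure equivalent to $\Gamma^{*\infty}$. If $\Sigma$ is finite, this holds because the kernel of the quotient map onto $\Sigma$ is isomorphic to $\Gamma^{*\infty}$. If $\Sigma$ is infinite, apply Lemma \ref{lem.absorb} to a Bernoulli action of $\Gamma^{*\infty}*\Sigma$, the orbit equivalence relation of $\Sigma$ being ergodic and, by \cite{OW}, treeable. It thus suffices to consider $\Gamma^{*\infty}*\Z$. This group is isomorphic to the kernel of its natural quotient map onto $\Z/2\Z$, and hence has a self-coupling of index $2$.
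\end{proof}

\end{document}
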